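\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tp}{\widetilde{\partial}}
\newcommand{\ho}{\hat\omega}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\lifespan}{LifeSpan}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf Exact life-span of solutions to semilinear wave equations\\
with or without time-dependent critical damping,\\[3pt]
and the necessity of the null condition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
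\end{center}

\begin{quote}\footnotesize
{\bf Abstract.}
We study the blowup of small solutions to
\[
\pa_t^2u-\Delta u+\frac{\mu}{1+t}\pa_tu=F(\pa_tu,\nabla u),\qquad (u,\pa_tu)|_{t=0}=\ep(f,g),
\]
in $\R^N$, where $N\ge2$, $\mu\ge0$, and $F$ is an arbitrary real homogeneous polynomial of degree $2\le p\le 1+\frac{2}{N+\mu-1}$. We find the asymptotics of the lifespan as $\ep\to0$, including the constant, for all smooth compactly supported data. No sign, symmetry or genericity condition is imposed. For $\mu=0$ this proves that the lower bound of John--H\"ormander type is sharp for these equations. In particular, a scalar quadratic equation of this form in $\R^3$ which violates the null condition blows up for all nontrivial small data. We also find the limiting shape of the boundary of the maximal development. The proof replaces positive test functions by a stability theorem for plane blowup solutions, applied after a large Lorentz boost.
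\end{quote}

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{ndw}
\begin{cases}
\pa_t^2u-\Delta u+\dfrac{\mu}{1+t}\pa_tu=F(\pa u), & (t,x)\in(0,T)\times\R^N,\\
u(0,x)=\ep f(x),\quad \pa_tu(0,x)=\ep g(x), & x\in\R^N.
\end{cases}
\end{equation}
Here $N\ge2$, $\mu\ge0$, $\pa u=(\pa_tu,\nabla u)$, and $F$ is a real homogeneous polynomial of degree $p\ge2$ on $\R^{1+N}$. The data $f,g$ are real, smooth and supported in $\{|x|\le R\}$. We assume that
\begin{equation}\label{theta}
\theta:=\frac{(N+\mu-1)(p-1)}{2}\le1,
\end{equation}
that is, $p$ does not exceed the Glassey exponent $p_G(n)=1+\frac2{n-1}$ of the shifted dimension $n=N+\mu$. The cases covered are
\[
(N,p,\mu)=(3,2,0),\qquad (2,3,0),\qquad (2,2,\mu)\ \text{ with }0\le\mu\le1 .
\]
Our aim is to decide which nonlinearities cause blowup, and to say exactly when it occurs.

The local theory is standard (see \cite{Hbook}). We write
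\[
\mathcal C(t,x)=\{(t',x')\;;\;0\le t'\le t,\ |x'-x|\le t-t'\}.
\]

\begin{proposition}\label{prop:local}
Problem \eqref{ndw} has a unique smooth solution $u_\ep$ on a maximal time interval. It vanishes for $|x|\ge t+R$, and it can be continued as long as $\pa u_\ep$ is bounded. Two smooth solutions in a cone $\mathcal C(t,x)$ with the same data coincide there.
\end{proposition}

\begin{definition}
Let $\lifespan(u_\ep)$ be the length of the maximal interval. For $q\in\R$ and $\omega\in\Sp$, the lifespan along the outgoing ray $x=(t+q)\omega$ is
\[
T_\ep(q,\omega)=\sup\{t>0\;;\;\text{\eqref{ndw} has a smooth solution on }\mathcal C(t,(t+q)\omega)\}.
\]
Clearly $\lifespan(u_\ep)\le T_\ep(q,\omega)$.
\end{definition}

Two lines of research lead to our question. The first concerns nonnegative nonlinearities. For $|u|^p$, Ikeda--Sobajima \cite{IS} proved blowup and upper bounds for the lifespan up to the Strauss exponent of dimension $N+\mu$, by testing the equation against positive solutions of the conjugate equation. For $|\pa_tu|^p$ without damping, blowup is due to John \cite{J81} when $N=3$, $p=2$, and to Zhou \cite{Z} for all $p\le p_G(N)$. The nonlinearity $|\nabla u|^p$ is treated by Shao--Takamura--Wang \cite{STW}. With damping, the range $p\le p_G(N+\mu)$ for $|\pa_tu|^p$ was reached by Hamouda--Hamza \cite{HH}, after Lai--Takamura \cite{LT} and Palmieri--Tu \cite{PT}. These arguments depend on the sign of the nonlinearity, and they estimate the order of the lifespan rather than its constant.

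The second line concerns general nonlinearities with $\mu=0$. Put $\ho=(-1,\omega)$. Small solutions are known to be global in the following cases.
\begin{itemize}
\item $N=3$, $p=2$, and the null condition $F(\ho)\equiv0$ holds (Christodoulou \cite{C86}, Klainerman \cite{K}).
\item $N=2$, $p=3$, and Agemi's condition $F(\ho)\ge0$ holds on $\Sp$ (Hoshiga \cite{Ho}, Kubo \cite{Ku}).
\end{itemize}
Without such a structure, the work of John \cite{J87}, H\"ormander \cite{H87,Hbook} and Godin \cite{G} bounds the lifespan from below by the blowup time of an asymptotic equation. The bound has long been expected to be sharp. For quasilinear equations, where the singularity is a shock, this was proved by Alinhac \cite{A} for generic data; see also Christodoulou \cite{C07} and Speck \cite{S}. For semilinear equations, sharpness is known in radially symmetric situations (see \cite{G,Hbook}). We know of no proof for general data, even for $F=(\pa_tu)^2$. When $F(\ho)$ changes sign, as for $F=\pa_tu\,\pa_1u$ or $F=\pa_1u\,\pa_2u$, we know of no proof that small solutions blow up at all.

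The following notation describes the expected answer.

\begin{definition}\label{def:tau}
The slow time is
\[
\tau_\ep(t)=\ep^{p-1}\int_0^t(1+s)^{-\theta}\,ds .
\]
Let $u_0$ solve \eqref{ndw} with $F=0$ and $\ep=1$. Its radiation field $V_0(q,\omega)$ is the limit, as $t\to\infty$, of $-(1+t)^{\mu/2}r^{(N-1)/2}\pa_tu_0(t,r\omega)$ at $r=t+q$; see Lemma \ref{lem:rad}. We put
\[
\varphi(q,\omega)=-\frac{p-1}{2}F(\ho)V_0(q,\omega)^{p-1},\qquad
\tau_*=\Big(\sup_{\R\times\Sp}\varphi\Big)^{-1},
\]
with the convention $1/0=\infty$. Since $V_0=0$ for $q\ge R$, the supremum is nonnegative.
\end{definition}

H\"ormander's asymptotic equation for \eqref{ndw}, and its solution with initial value $V_0$, are
\begin{equation}\label{asym}
\pa_\tau V=-\tfrac12F(\ho)V^p,\qquad V=V_0(1-\tau\varphi)^{-\frac1{p-1}} .
\end{equation}
Thus $\tau_*$ is the blowup time of $V$. Our main result says that this prediction is always correct.

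\begin{theorem}\label{main}
Assume \eqref{theta}. Then, for all $f,g\in C_c^\infty(\R^N)$,
\[
\lim_{\ep\to0}\tau_\ep\big(\lifespan(u_\ep)\big)=\tau_* .
\]
Moreover, $\tau_*<\infty$ if and only if $(f,g)\ne(0,0)$ and
\[
\begin{cases}
F(\ho)\neq0\ \text{ for some }\omega\in\Sp & \text{when }p=2,\\
F(\ho)<0\ \text{ for some }\omega\in\Sp & \text{when }p=3 .
\end{cases}
\]
\end{theorem}

The prediction remains correct after the first singularity has formed.

\begin{theorem}\label{shape}
Assume \eqref{theta}. For every $(q,\omega)\in\R\times\Sp$,
\[
\lim_{\ep\to0}\tau_\ep\big(T_\ep(q,\omega)\big)=\Big(\sup_{q'\ge q}\varphi(q',\omega)\Big)^{-1}.
\]
\end{theorem}

\begin{remark}
Let $\mu=0$. Theorem \ref{main} shows that the null condition ($N=3$, $p=2$) and Agemi's condition ($N=2$, $p=3$) are necessary as well as sufficient for small data global existence. If they fail, then every nontrivial pair $(f,g)$ blows up for all small $\ep$. For $N=3$ the formula reads
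\[
\lim_{\ep\to0}\ep\log\lifespan(u_\ep)=\frac{2}{\max\big(-F(\ho)\,\pa_q\mathcal F(q,\omega)\big)},\qquad
\mathcal F=\frac{\mathsf Rg-\pa_q\mathsf Rf}{4\pi},
\]
where $\mathsf R$ is the Radon transform.
\end{remark}

\begin{remark}
For $N=p=2$ the theorem gives
\[
\ep\,\lifespan(u_\ep)^{\frac{1-\mu}2}\to\tfrac{1-\mu}{2}\tau_*\quad(0\le\mu<1),\qquad
\ep\log\lifespan(u_\ep)\to\tau_*\quad(\mu=1).
\]
So the shift of dimension from $N$ to $N+\mu$, found in \cite{IS} for $|u|^p$, gives the exact law for every quadratic form which violates the null condition. Systems, and nonlinearities which are not homogeneous polynomials, are not treated here.
\end{remark}

\begin{remark}
The lower bound in Theorem \ref{main} follows H\"ormander's method of approximate solutions, combined with the weighted estimates of Keel--Smith--Sogge \cite{KSS}. For $\mu=0$ it is not new.

The main point is the upper bound. The maximum of $\varphi$ may be degenerate, so we do not analyze the first singularity. Sard's theorem provides a point slightly ahead of it where the predicted singular set is spacelike. After a large Lorentz boost, the solution near that point is close to a plane blowup solution, and we prove that such blowup persists under perturbation.

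Expansions at a spacelike blowup surface go back to Kichenassamy--Littman \cite{KL}. Stability of ODE blowup was proved by spectral methods for power nonlinearities in \cite{DS}, and a one-dimensional equation with a derivative nonlinearity was studied in \cite{GLM}. We use instead the iteration by rescaling and refitting that is familiar from regularity theory.
\end{remark}

Section 2 constructs the radiation field and the plane blowup solutions, and proves the persistence of blowup. Section 3 contains the proofs of the two theorems. Throughout,
\[
\kappa=\frac1{p-1}\le1,\qquad \theta_0=\frac{(N-1)(p-1)}2,\qquad \Box=\pa_t^2-\Delta,\qquad r=|x|,
\]
and $\|\cdot\|$ is the $L^2$ norm in $x$.

\section{Special solutions of linear and nonlinear wave equations}

\subsection{The radiation field}

Put $w=\ep^{-1}(1+t)^{\mu/2}u$ and
\[
m(t)=\frac{\mu(2-\mu)}{4(1+t)^2},\qquad \tp w=\Big(\pa_tw-\frac{\mu w}{2(1+t)},\ \nabla w\Big).
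\]
Then \eqref{ndw} becomes
\begin{equation}\label{weq}
\Box w+mw=\ep^{p-1}(1+t)^{\theta_0-\theta}F(\tp w).
\end{equation}
Let $Z$ denote the fields $\pa_j$ and $\Omega_{jl}=x_j\pa_l-x_l\pa_j$, which commute with $\Box+m$. Define
\[
E_k(w)=\sum_{|\alpha|\le k}\big(\|\pa Z^\alpha w\|^2+m\|Z^\alpha w\|^2\big)^{1/2}.
\]
Since $0\le\mu\le1$, we have $m\ge0$ and $m'\le0$, and
\begin{equation}\label{energy}
\sum_{|\alpha|\le k}\|Z^\alpha\tp w\|\le C_kE_k(w),\qquad
\frac{d}{dt}E_k(w)\le\sum_{|\alpha|\le k}\|Z^\alpha(\Box+m)w\| .
\end{equation}
Both inequalities also hold when all norms are taken over $\{r\ge t-L\}$.

\begin{lemma}\label{lem:rad}
Let $w_0=(1+t)^{\mu/2}u_0$. There is a real function $V_0\in\bigcap_kH^k(\R\times\Sp)$, vanishing for $q\ge R$, with the following properties.

\noindent{\bf (i)} $\|\tp w_0-\ho\,r^{-\frac{N-1}2}V_0(r-t,\omega)\|\to0$ as $t\to\infty$.

\noindent{\bf (ii)} For $U_0\in C_c^\infty(\R\times\Sp)$,
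\[
\limsup_{t\to\infty}E_k\big(w_0-r^{-\frac{N-1}2}U_0(r-t,\omega)\big)\le C_k\|V_0-\pa_qU_0\|_{H^k}.
\]

\noindent{\bf (iii)} If $(f,g)\ne(0,0)$, then $V_0(\cdot,\omega)$ takes both signs for a dense set of $\omega$.
\end{lemma}

\begin{proof}
The Fourier transform satisfies $\pa_t^2\hat w_0+(|\xi|^2+m)\hat w_0=0$, so $|\pa_t\hat w_0|^2+(|\xi|^2+m)|\hat w_0|^2$ is nonincreasing. Since $m$ is integrable, the limit
\[
a(\xi)=\lim_{t\to\infty}e^{it|\xi|}(\pa_t\hat w_0-i|\xi|\hat w_0)=A_1(|\xi|)\hat f(\xi)+A_2(|\xi|)\hat g(\xi)
\]
exists for $\xi\neq0$. It is continuous there, bounded, and rapidly decreasing. By dominated convergence, $m^{1/2}\|w_0\|\to0$, and $\|\pa(w_0-w_\infty)\|\to0$ for the real free wave $w_\infty$ with the same amplitude $a$.

A free wave of finite energy has a radiation field in the sense of (i) (see \cite{F}). It is given by
\begin{equation}\label{FT}
\int_\R e^{-i\rho q}V_0(q,\omega)\,dq=c\,\rho^{\frac{N-1}2}a(\rho\omega)\qquad(\rho>0),
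\end{equation}
where $c\ne0$ depends only on $N$. Indeed, this is the stationary phase formula when $a\in C_c^\infty(\R^N\setminus\{0\})$, and the general case follows by density. This proves (i). The support property follows from finite speed of propagation.

The same argument applies to $Z^\alpha w_0$. By \eqref{FT}, $\pa_j$ acts on radiation fields as $\omega_j\pa_q$, and $\Omega_{jl}$ acts as itself. Hence $V_0\in H^k$ for all $k$. The function $r^{-(N-1)/2}U_0(r-t,\omega)$ has radiation field $\pa_qU_0$, with the same action of $Z$, and (ii) follows.

Suppose that $V_0(\cdot,\omega)\equiv0$ for all $\omega$ in an open set. Since $a(\rho\omega)$ is real analytic in $\omega$, we get $a\equiv0$. As $w_0$ is real, $\hat w_0$ and $\pa_t\hat w_0$ then tend to zero for each $\xi\ne0$. Gronwall's inequality from $t=\infty$ gives $w_0=0$. So $V_0(\cdot,\omega)\not\equiv0$ for a dense set of $\omega$ when $(f,g)\neq(0,0)$. Finally, \eqref{FT} gives
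\[
\int_\R V_0(q,\omega)e^{-\delta^2q^2}dq=O(\delta^{\frac{N-1}{2}})\qquad(\delta\to0).
\]
Hence $V_0(\cdot,\omega)$ vanishes identically if it does not change sign. This proves (iii).
\end{proof}

The criterion for $\tau_*<\infty$ in Theorem \ref{main} follows at once from (iii).

\subsection{Plane blowup solutions}

Let $e_0=(1,0,\dots,0)$, and let $G$ be a homogeneous polynomial of degree $p$ with $G(e_0)=\kappa$.

\begin{definition}
For $T\in\R$ and small $\beta\in\R^N$, set
\[
P_{T,\beta}(t,x)=c(\beta)\,(T-t-\beta\cdot x)^{-\kappa}\,(1,\beta),\qquad
c(\beta)=\Big(\frac{\kappa(1-|\beta|^2)}{G(1,\beta)}\Big)^{\kappa}.
\]
\end{definition}

A direct computation shows that $P_{T,\beta}$ is the gradient of a solution to $\Box v=G(\pa v)$. In particular $P_{0,0}=\sigma^{-\kappa}e_0$, where $\sigma=-t$. Write $dG(e_0)=(\kappa+1,b)$; the first entry is given by Euler's identity. The linearized equation at $P_{0,0}$, for a gradient $W=(W_0,W')$, is the following wave equation with scale-invariant coefficients:
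\begin{equation}\label{lin}
\pa_tW_0=\dv W'+\frac{(\kappa+1)W_0+b\cdot W'}{\sigma},\qquad \pa_tW'=\nabla W_0 .
\end{equation}
Since $\nabla c(0)=-b$, the part of $P_{T,\beta}-P_{0,0}$ which is linear in $(T,\beta)$ is
\[
Y_{T,\beta}=\big(\kappa\sigma^{-\kappa-1}(\beta\cdot x-T)-\sigma^{-\kappa}\,b\cdot\beta,\ \ \sigma^{-\kappa}\beta\big).
\]
It solves \eqref{lin}. The next lemma says that all other solutions are of lower order at the origin. We use the closed cylinders
\[
\mathcal R=[-2,-1]\times\overline B_3,\qquad \mathcal R'=[-3,-\tfrac12]\times\overline B_4,\qquad \mathcal D=[-2,1]\times\overline B_3 .
\]
Norms on these sets include time derivatives.

\begin{lemma}\label{lem:lin}
For every $b_0>0$ there are an integer $k>N+2$ and a constant $C$ with the following property. Let $|b|\le b_0$ and $t_0\in[-2,-1]$. Let $W$ be a smooth solution of \eqref{lin} in $\{t_0\le t<0,\ |x|\le1-t\}$ with $\|W(t_0)\|_{H^k(B_{1-t_0})}\le1$. Then there are $T,\beta$ with $|T|+|\beta|\le C$ such that
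\[
\big\|\lambda^\kappa(W-Y_{T,\beta})(\lambda\,\cdot)\big\|_{H^k(\mathcal R')}\le C\lambda^{\kappa/2}\qquad(0<\lambda\le\tfrac14).
\]
\end{lemma}

\begin{proof}
Take an integer $J\ge b_0$, and put $A=\kappa+\frac32+J$, $j_0=J+N+3$ and $k=j_0+J+N+6$. Spatial derivatives commute with \eqref{lin}. The energy inequality in the cone therefore gives
\begin{equation}\label{crude}
\|W(t)\|_{H^k(B_1)}\le C\sigma^{-A}.
\end{equation}
In particular $W=O(\sigma^{-A})$ in $C^{k-N}(\overline B_1)$. We improve this by means of
\begin{equation}\label{odes}
\pa_tW'=\nabla W_0,\qquad \pa_t(\sigma^{\kappa+1}W_0)=\sigma^{\kappa+1}\dv W'+\sigma^\kappa b\cdot W' .
\end{equation}
Suppose that $W=O(\sigma^{-a})$ in $C^j$, where $a\in\kappa+\frac32+\{0,1,2,\dots\}$. Integrating \eqref{odes} gives
\[
W'=O(\sigma^{1-a}),\qquad W_0=O(\sigma^{1-a}+\sigma^{-\kappa-1})\qquad\text{in }C^{j-1}.
\]
After $J+1$ steps we have $W=O(\sigma^{-\kappa-1})$ in $C^{j_0+5}$.

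Another use of \eqref{odes} gives $W'=O(\sigma^{-\kappa})$ and $\sigma^{\kappa+1}W_0=\alpha(x)+O(\sigma)$ in $C^{j_0+4}$, for some function $\alpha$. Insert this into the first equation of \eqref{odes}, and the result into the second. We obtain, in $C^{j_0+2}(\overline B_1)$,
\begin{align*}
W'&=\kappa^{-1}\sigma^{-\kappa}\nabla\alpha+O(\sigma^{-\kappa/2}),\\
W_0&=\sigma^{-\kappa-1}\alpha-\kappa^{-1}\sigma^{-\kappa}\,b\cdot\nabla\alpha+O(\sigma^{-\kappa/2}).
\end{align*}
Choose $T=-\alpha(0)/\kappa$ and $\beta=\nabla\alpha(0)/\kappa$. By Taylor's formula for $\alpha$,
\[
\lambda^j|\nabla^j(W-Y_{T,\beta})|\le C\lambda^{-\kappa/2}\quad\text{on }\lambda\mathcal R'\qquad(0\le j\le j_0).
\]
For $j_0<j\le k$ we have $\nabla^jY_{T,\beta}=0$, and \eqref{crude} gives
\[
\lambda^{j-N/2}\|\nabla^jW(t)\|_{L^2(B_{4\lambda})}\le C\lambda^{j-N/2-A}\le C\qquad(-3\lambda\le t\le-\lambda/2).
\]
This bounds all spatial derivatives. The rescaled function again solves \eqref{lin}, which expresses its time derivatives through spatial ones.
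\end{proof}

We can now prove that plane blowup persists.

\begin{proposition}\label{prop:stab}
For every $M>0$ there are an integer $k$ and $\eta_0>0$ with the following property. Let $G(e_0)=\kappa$, let the coefficients of $G$ be bounded by $M$, and let $\ell\in C^\infty(\mathcal D;\R^{1+N})$ satisfy $\|\ell\|_{C^k(\mathcal D)}\le\eta_0$. Then there is no $v\in C^\infty(\mathcal D)$ such that
\[
\Box v=G(\pa v)+\ell\cdot\pa v\ \text{ in }\mathcal D,\qquad \|\pa v-P_{0,0}\|_{H^k(\mathcal R)}\le\eta_0 .
\]
\end{proposition}

\begin{proof}
Take $k$ from Lemma \ref{lem:lin}, with $b_0$ corresponding to coefficients bounded by $2M$. Let $(v,G,\ell)$ solve the equation in $\mathcal D$, with $G(e_0)=\kappa$ and coefficients bounded by $2M$. Put
\[
W=\pa v-P_{0,0},\qquad \eta=\|W\|_{H^k(\mathcal R)},\qquad \nu=\|\ell\|_{C^k(\mathcal D)} .
\]
Let $0<\lambda\le\frac18$, and assume that $\eta+\nu$ is small in terms of $\lambda$. Below, $C$ is independent of $\lambda$.

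There is $t_0\in[-2,-1]$ with $\|W(t_0)\|_{H^k(B_3)}\le\eta$. Let $W^L$ solve \eqref{lin} with the same data at $t_0$. On $\{t_0\le t\le-\lambda/2,\ |x|\le 1-t\}$, the function $W$ solves \eqref{lin} up to polynomial terms of degree at least two and the term $\ell\cdot(P_{0,0}+W)$. Energy and Moser estimates, with the equation used for time derivatives, give
\[
\|W-W^L\|_{H^k(\lambda\mathcal R')}\le C_\lambda(\eta^2+\nu).
\]
Apply Lemma \ref{lem:lin} to $W^L$. It provides $T,\beta$ with $|T|+|\beta|\le C\eta$. Since $P_{T,\beta}=P_{0,0}+Y_{T,\beta}+O_\lambda(\eta^2)$ in $C^k(\lambda\mathcal R')$, we obtain
\begin{equation}\label{refit}
\big\|\lambda^\kappa(\pa v-P_{T,\beta})(\lambda\,\cdot)\big\|_{H^k(\mathcal R')}\le C\lambda^{\kappa/2}\eta+C_\lambda(\eta^2+\nu).
\end{equation}

Put $\varrho=\sqrt{1-|\beta|^2}$. Let $\Lambda=I+O(|\beta|)$ be the Lorentz boost for which $(t,x)=\Lambda(t',x')$ satisfies $t+\beta\cdot x=\varrho t'$. The map $\Phi(z)=Te_0+\lambda\Lambda z$ sends $\mathcal D$ into $\mathcal D$, and $\mathcal R$ into $\lambda\mathcal R'$. Define
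\begin{gather*}
\tilde v=c(\beta)^{-1}(\lambda\varrho)^{\kappa-1}\,v\circ\Phi,\qquad
\tilde\ell=\lambda\Lambda^{-1}(\ell\circ\Phi),\\
\tilde G(\xi)=c(\beta)^{p-1}\varrho^{p-2}\,G\big((\Lambda^{\top})^{-1}\xi\big).
\end{gather*}
Then $(\tilde v,\tilde G,\tilde\ell)$ solves an equation of the same form in $\mathcal D$, and $P_{T,\beta}$ is transformed into $P_{0,0}$. In particular $\tilde G(e_0)=\kappa$. The coefficients of $\tilde G-G$ are $O(\eta)$. By \eqref{refit}, the new quantities satisfy
\begin{gather*}
\tilde\eta\le C\lambda^{\kappa/2}\eta+C_\lambda(\eta^2+\nu),\qquad \tilde\nu\le2\lambda\nu,\\
\|\pa\tilde v\|_{L^\infty(\mathcal D)}\le2\lambda^\kappa\|\pa v\|_{L^\infty(\mathcal D)} .
\end{gather*}

Fix $\lambda$ so that $C\lambda^{\kappa/2}\le\frac14$ and $2\lambda^\kappa\le\frac14$. If $\eta+4C_\lambda\nu$ is small, then this quantity is at least halved by the step. So, for small $\eta_0$, the step can be repeated indefinitely, and the coefficients stay bounded by $2M$. We obtain functions $v_j$ with $\pa v_j\to P_{0,0}$ in $H^k(\mathcal R)$, while $\|\pa v_j\|_{L^\infty(\mathcal D)}\le4^{-j}\|\pa v\|_{L^\infty(\mathcal D)}\to0$. This is impossible.
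\end{proof}

\section{Proof of blowup phenomena and estimates for lifespan}

\subsection{Preliminaries}

We write $\tau=\tau_\ep(t)$ and $\dot\tau=\ep^{p-1}(1+t)^{-\theta}$. For $t\ge2$,
\begin{equation}\label{slow}
t\dot\tau\le\tau\le Ct\dot\tau\log t,\qquad |\pa_t^j\dot\tau|\le C_j\dot\tau\,t^{-j}.
\end{equation}
Near the light cone we use the coordinates $(t,q,\omega)$ with $q=r-t$, and the unknowns
\[
\psi=r^{\frac{N-1}2}w,\qquad \bp=r^{\frac{N-1}2}\tp w .
\]
Subscripts on $\psi$ denote derivatives in these coordinates. Then
\begin{equation}\label{pdef}
\bp=\ho\,\psi_q+\Big(\psi_t-\frac{\mu\psi}{2(1+t)},\ \frac{\nabla_\omega\psi}{r}-\frac{(N-1)\psi}{2r}\,\omega\Big).
\end{equation}
With $c_N=(N-1)(N-3)/4$, equation \eqref{weq} reads
\begin{equation}\label{psieq}
\psi_{tt}-2\psi_{tq}=\frac{(\Delta_\omega-c_N)\psi}{r^2}-m\psi+\dot\tau\Big(\frac{1+t}{r}\Big)^{\theta_0}F(\bp).
\end{equation}
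Sobolev's inequality on $[r,r+1]\times\Sp$ and on the unit ball gives
\begin{equation}\label{sob}
|\phi(x)|\le C\langle x\rangle^{-\frac{N-1}2}\sum_{|\alpha|\le N}\|Z^\alpha\phi\|_{L^2(\{x'\,;\,||x'|-|x||\le2\})}.
\end{equation}

\begin{lemma}\label{lem:kss}
Let $k\ge2N$ and $1\le t_0\le T$. Let $e$ be smooth on $[t_0,T]\times\R^N$ and compactly supported in $x$, and put
\[
X(T)=E_k(e)(t_0)+\sum_{|\alpha|\le k}\int_{t_0}^T\|Z^\alpha(\Box+m)e\|\,dt .
\]
Then
\[
\ep^{p-1}\sum_{|\alpha|\le k}\int_{t_0}^T(1+t)^{\theta_0-\theta}\|Z^\alpha F(\tp e)\|\,dt\le C\tau_\ep(T)X(T)^p .
\]
\end{lemma}

\begin{proof}
Write $X=X(T)$, so that $E_k(e)\le X$ by \eqref{energy}. In each term of $Z^\alpha F(\tp e)$, all factors but one carry at most $k/2$ derivatives. Applying \eqref{sob} to these factors on dyadic annuli, we get
\[
\|Z^\alpha F(\tp e)\|\le CX^{p-2}\sum_{|\alpha'|\le k}\|\langle x\rangle^{-\theta_0/2}Z^{\alpha'}\tp e\|^2 .
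\]
It therefore suffices to prove that
\begin{equation}\label{kss}
\int_{t_0}^T(1+t)^{\theta_0-\theta}\|\langle x\rangle^{-\theta_0/2}Z^{\alpha'}\tp e\|^2dt\le CX^2\int_0^T(1+t)^{-\theta}dt .
\end{equation}
We use the local energy estimate for free waves $\phi$,
\[
\|\pa\phi\|_{L^2(\R\times B_\rho)}\le C\rho^{1/2}\|\pa\phi(0)\| ,
\]
which is \cite[Lemma 2.2]{SS} after scaling. If $\mu=0$, we apply it with Duhamel's formula for dyadic $1\le\rho\le T$, and use the energy for $r\ge T$. This gives \eqref{kss}.

If $\mu>0$, then $N=p=2$ and $\theta_0=\frac12$. We argue in the same way on each dyadic time interval $[S,2S]$, treating $mZ^{\alpha'}e$ as a source. Its $L^1_tL^2_x$ norm there is at most $CX$. Hardy's inequality $\|r^{-1/4}\phi\|\le C\|\phi\|^{3/4}\|\nabla\phi\|^{1/4}$ controls the term $e/(1+t)$ in $\tp e$. Each interval contributes at most $CS^{1-\theta}X^2$, and \eqref{kss} follows.
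\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}}

\begin{proposition}\label{prop:lower}
Let $\tau'<\tau_*$ and $k\ge2N$. For small $\ep$, the solution exists while $\tau_\ep(t)\le\tau'$, and $E_k(w)\le C_k$ there. If $0<\tau_1\le\tau'$ and $\tau_\ep(t_1)=\tau_1$, then for every $L>0$,
\[
\psi_q(t_1)\to V(\tau_1)\quad\text{in }C^\infty([-L,\infty)\times\Sp)\quad\text{as }\ep\to0,
\]
where $V$ is given by \eqref{asym}.
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Choose $U_0\in C_c^\infty(\R\times\Sp)$ with $\|V_0-\pa_qU_0\|_{H^{k+N}}\le\eta$. This is possible because $q$-derivatives of test functions are dense in $H^{k+N}$. Let $V^\eta$ solve the asymptotic equation with initial value $\pa_qU_0$. On $[0,\tau']$ it is bounded in $H^k\cap C^k$ uniformly in $\eta$, and $\|V^\eta-V\|_{C^k}\le C\eta$. Its support in $q$ is compact. Put
\[
U=-\int_q^\infty V^\eta\,dq',\qquad w_a=\zeta(r/t)\,r^{-\frac{N-1}2}U(\tau_\ep(t),r-t,\omega),
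\]
where $\zeta$ is smooth, vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$.

Insert $\zeta(r/t)U$ into \eqref{psieq}. The terms $-2\dot\tau\pa_\tau V^\eta$ and $\dot\tau F(\ho)(V^\eta)^p$ cancel. By \eqref{slow}, for large $t$ the remaining terms and their $Z$-derivatives are $O_\eta(t^{-2})$, and they are supported in $-t\le q\le C_\eta$. So the residual of $w_a$ in \eqref{weq}, with up to $k$ derivatives $Z$, has $L^2$ norm at most $C_\eta t^{-3/2}$. For $t$ large in terms of $\eta$ we also have
\[
E_k(w_a)\le C,\qquad |Z^\alpha\tp w_a|\le Ct^{-\frac{N-1}2}\quad(|\alpha|\le k),
\]
with $C$ independent of $\eta$.

Fix a large $t_0=t_0(\eta)$ such that these bounds hold for $t\ge t_0$ and $C_\eta t_0^{-1/2}\le\eta$. As $\ep\to0$, we have $w\to w_0$ smoothly on $[0,t_0]$. By Lemma \ref{lem:rad} {\bf (ii)} we may therefore assume that $e=w-w_a$ satisfies $E_k(e)(t_0)\le C\eta$.

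Let $X(t)$ be as in Lemma \ref{lem:kss}, and suppose that $X(t)\le1$. Every term of
\[
F(\tp w_a+\tp e)-F(\tp w_a)-F(\tp e)
\]
contains factors of both kinds and is supported in $r\ge t/4$. By \eqref{sob}, these terms and their $Z$-derivatives have $L^2$ norm at most $Ct^{-\theta_0}X(t)$. Lemma \ref{lem:kss} now gives
\[
X(t)\le C\eta+C\int_{t_0}^t\dot\tau X\,dt'+CX(t)^p\qquad(\tau_\ep(t)\le\tau').
\]
For small $\eta$, Gronwall's inequality and continuity yield $X\le C\eta$. This proves existence and the bound on $E_k(w)$.

On $-L\le q\le R$, the function $\psi$ is bounded in $C^{k-N}$, since it vanishes at $q=R$. Hence $X\le C\eta$ and \eqref{sob} give $\|\psi_q(t_1)-V(\tau_1)\|_{C^{k-N}}\le C\eta+o(1)$. Since $k$ and $\eta$ are arbitrary, the convergence follows.
\end{proof}

This proves that $\liminf\tau_\ep(\lifespan(u_\ep))\ge\tau_*$. If $\tau_*=\infty$, both theorems follow. From now on we assume $\tau_*<\infty$.

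\subsection{Approximation beyond the first singularity}

Put $\tau_1=\tau_*/2$, define $t_1$ by $\tau_\ep(t_1)=\tau_1$, and fix $L>0$. Note that $t_1\to\infty$ as $\ep\to0$. Solve the asymptotic equation backward from the value $\psi_q(t_1)$ at $\tau_1$. Let $V_\ep$ be the resulting value at $\tau=0$, and put $\varphi_\ep=-\frac{p-1}2F(\ho)V_\ep^{p-1}$. By Proposition \ref{prop:lower},
\[
V_\ep\to V_0,\qquad \varphi_\ep\to\varphi\qquad\text{in }C^\infty([-L,\infty)\times\Sp).
\]
Using $V_\ep$ in place of $V_0$ makes the error of approximation a negative power of $t_1$.

We switch off the nonlinearity where it would cause an earlier singularity. Let $h=t_1^{-\gamma}$. Let $\tau_0$ and $\tau_2\ge\frac32\tau_1$ be numbers which may depend on $\ep$ but stay bounded. Let $\chi(\tau,q,\omega)\in[0,1]$ be smooth and equal to $1$ for $\tau\le\tau_1$. Assume that its derivatives of order $j$ are $O(h^{-j})$, and that
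\begin{equation}\label{hyp}
1-\varphi_\ep\int_0^\tau\chi\,d\tau'\ge c_0\,(h+|\tau-\tau_0|)\qquad(\tau_1\le\tau\le\tau_2,\ q\ge-L)
\end{equation}
with a fixed $c_0>0$. Then
\[
V^\chi=V_\ep\Big(1-\varphi_\ep\int_0^\tau\chi\,d\tau'\Big)^{-\kappa}
\]
solves $\pa_\tau V^\chi=-\frac12\chi F(\ho)(V^\chi)^p$, with $V^\chi(\tau_1)=\psi_q(t_1)$. The \emph{truncated equation} is \eqref{weq} with $F$ replaced by $\chi F$. Its solution agrees with the original one for $t\le t_1$, and we keep the letters $w,\psi,\bp$ for it. Let $\Gamma$ denote the fields $t\pa_t$, $\pa_q$, $\Omega_{jl}$ in the coordinates $(t,q,\omega)$.

\begin{lemma}\label{lem:trunc}
For every $k$ there is $\gamma\in(0,\frac18)$, depending on the cutoff only through $c_0$ and the bounds for $\tau_0,\tau_2$, such that the following holds for small $\ep$. The truncated equation has a smooth solution on $\{q\ge-L,\ \tau_1\le\tau\le\tau_2\}$, and there
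\[
|\Gamma^\alpha(\psi_q-V^\chi)|\le t_1^{-1/4}\qquad(|\alpha|\le k).
\]
\end{lemma}

\begin{proof}
The exponents $C$ in the expressions $h^{-C}$ below may depend on the number of derivatives, but not on $\gamma$. Only finitely many of them are used, and $\gamma$ is chosen small in terms of these. Put $\mathcal M=[-L,R]\times\Sp$. We make the bootstrap assumption
\begin{equation}\label{boot}
|\bp-\ho V^\chi|\le1\quad\text{on }[t_1,t']\times\mathcal M .
\end{equation}
Together with \eqref{hyp} it gives
\begin{equation}\label{logint}
\int_{t_1}^{t'}\dot\tau\,\big(1+\|\bp\|_{L^\infty(\mathcal M)}+\|V^\chi\|_{L^\infty(\mathcal M)}\big)^{p-1}dt\le C\log(1/h).
\end{equation}

\emph{Step 1: spatial derivatives.} Take the energies $E_j$ over $\{q\ge-L\}$. There the fields $Z$ and the fields $\pa_q,\Omega_{jl}$ define equivalent Sobolev norms. By \eqref{energy} and Moser's inequality on $\mathcal M$,
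\[
\frac{d}{dt}E_j\le C_j\dot\tau\|\bp\|_{L^\infty(\mathcal M)}^{p-1}\big(E_j+h^{-j}E_{j-1}\big),\qquad E_{-1}=0 .
\]
Induction on $j$ and \eqref{logint} give $E_j\le h^{-C}$. For $t_1/2\le t\le t_1$ the same bound holds by Proposition \ref{prop:lower}. Recall that $\psi=0$ for $q\ge R$. So Sobolev's inequality bounds all $(q,\omega)$-derivatives of $\bp$, $\psi$ and $\psi_t$ by $h^{-C}$.

\emph{Step 2: time derivatives.} We claim that
\begin{equation}\label{sym}
|\pa_t^j\pa_{q,\omega}^\alpha\psi|\le h^{-C}t^{-j}.
\end{equation}
The left side of \eqref{psieq} is $(\pa_t-2\pa_q)\psi_t$. Its backward characteristics reach $q=R$ within time $(L+R)/2$. By Step 1 and \eqref{slow}, the right side and its $(q,\omega)$-derivatives are $O(h^{-C}/t)$. Integration along the characteristics proves \eqref{sym} for $j=1$.

Assume \eqref{sym} up to order $j\ge1$, and apply $\pa_t^j\pa_{q,\omega}^\alpha$ to the equation. By \eqref{pdef}, the right side is bounded by
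\[
h^{-C}t^{-j-1}+h^{-C}t^{-1}\sum_{|\alpha'|\le|\alpha|}|\pa_t^{j+1}\pa_{q,\omega}^{\alpha'}\psi| .
\]
Since $h^{-C}t^{-1}\le1$, Gronwall's inequality along the characteristics proves \eqref{sym} for $j+1$. Each step loses an initial time interval of bounded length. This is harmless, because we start from $t_1/2$.

\emph{Step 3: comparison.} By \eqref{pdef} and \eqref{sym}, $\bp=\ho\psi_q+O(h^{-C}/t)$. Hence the equation becomes
\[
\psi_{tq}=-\tfrac12\dot\tau\chi F(\ho)\psi_q^p+O(h^{-C}t^{-2}).
\]
Subtract the equation for $V^\chi$, and use Gronwall's inequality with \eqref{logint}. We get
\[
|\psi_q-V^\chi|+|\bp-\ho V^\chi|\le h^{-C}t_1^{-1}.
\]
At $t=t_1$ this bound follows from Proposition \ref{prop:lower} and Step 2 alone, so \eqref{boot} holds initially. For small $\gamma$ the bound improves \eqref{boot}, and the solution continues up to $\tau_2$.

Finally, the $\Gamma$-derivatives of $\psi_q$ and of $V^\chi$ up to order $2k$ are at most $h^{-C}$. By \eqref{slow}, $\log t$ ranges over an interval whose length is bounded below. Interpolation in the variables $(\log t,q,\omega)$ gives $|\Gamma^\alpha(\psi_q-V^\chi)|\le h^{-C}t_1^{-1/2}\le t_1^{-1/4}$ for $|\alpha|\le k$.
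\end{proof}

To return to the original equation we use the following geometric fact. Let $(t',q',\omega')$ lie in the backward cone of $(t,q,\omega)$, with $t'\ge t_1$, $q\ge-L$ and $q'\le R$. Then
\begin{equation}\label{causal}
q'\ge q,\qquad |\omega'-\omega|\le Ct_1^{-1/2}.
\end{equation}
Indeed, the cone condition reads $rr'|\omega-\omega'|^2\le(q'-q)\big(2(t-t')-(q'-q)\big)$. In the region $q'\ge R$ the solution vanishes, so the cutoff plays no role there.

\subsection{Proof of Theorem \ref{shape} and of the upper bound in Theorem \ref{main}}

Fix $(q_1,\omega_0)$ and $L>|q_1|+1$, and put
\[
\tau^\sharp=\Big(\sup_{q\ge q_1}\varphi(q,\omega_0)\Big)^{-1}\ge\tau_* .
\]
Let $\chi_0(\tau)\in[0,1]$ be smooth, equal to $1$ for $\tau\le\tau_1$ and to $0$ for $\tau\ge\frac32\tau_1=\frac34\tau_*$.

\begin{proof}[Proof of the lower bound in Theorem \ref{shape}]
Let $\frac32\tau_1\le\tau_2<\tau^\sharp$. Choose $\delta>0$ so that $\tau_2\varphi\le1-\delta$ on the set $\{q\ge q_1-2\delta,\ |\omega-\omega_0|\le2\delta\}$. Take a smooth $\chi_1(q,\omega)\in[0,1]$ supported in this set and equal to $1$ on $\{q\ge q_1-\delta,\ |\omega-\omega_0|\le\delta\}$.

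For $\chi=\chi_0+(1-\chi_0)\chi_1$, the left side of \eqref{hyp} is bounded below by a positive constant. So Lemma \ref{lem:trunc} applies. Let $\tau_\ep(t_2)=\tau_2$. By \eqref{causal}, the truncated solution solves the original equation in $\mathcal C(t_2,(t_2+q_1)\omega_0)$. Hence $\liminf\tau_\ep(T_\ep(q_1,\omega_0))\ge\tau^\sharp$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{shape}]
We may assume that $\tau^\sharp<\infty$, and that $\omega_0$ is the first coordinate vector. Write $x=(x_1,y)$.

\emph{Step 1: a nondegenerate point.} Let $B\in(0,1/\tau^\sharp)$ be a regular value of $\varphi(\cdot,\omega_0)$. By Sard's theorem, $B$ can be taken arbitrarily close to $1/\tau^\sharp$. It suffices to prove that $\limsup\tau_\ep(T_\ep(q_1,\omega_0))\le1/B$.

Let $q_0$ be the largest solution of $\varphi(q,\omega_0)=B$. Then $q_1<q_0<R$, and $\varphi(q,\omega_0)<B$ for $q>q_0$. Moreover,
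\[
A:=-\pa_q\varphi(q_0,\omega_0)/B>0,\qquad V_*:=V_0(q_0,\omega_0)\ne0 .
\]
Since $\varphi_\ep\to\varphi$ in $C^1$, there are $c,\delta>0$ such that, for small $\ep$,
\begin{equation}\label{record}
\varphi_\ep(q',\omega_0)\le\varphi_\ep(q,\omega_0)-c\,(q'-q)\qquad(|q-q_0|\le\delta,\ \ q\le q'\le R).
\end{equation}
Put
\[
\tau_0=1/\varphi_\ep(q_0,\omega_0),\qquad D(\tau,q,\omega)=1-\tau\varphi_\ep(q,\omega),
\]
and define $t_0$ by $\tau_\ep(t_0)=\tau_0$. Then $\tau_0\to1/B$ and $\log t_0\le C\log t_1$.

\emph{Step 2: the boosted frame.} Let $h=t_1^{-\gamma}$, where $\gamma\in(0,\frac18)$ is fixed in Step 3, and let $H=h/\dot\tau(t_0)$. By \eqref{slow},
\begin{equation}\label{Hsize}
c\,ht_0\le H\le Cht_0\log(1/h).
\end{equation}
In particular $H\to\infty$ and $H/t_0\to0$. Introduce coordinates $(\tilde s,\tilde q,\tilde y)$ by
\[
x_1-t=q_0+h\tilde q,\qquad \frac{x_1+t}{2}=t_0+\frac{q_0}2+H\tilde s,\qquad y=\sqrt{hH}\,\tilde y .
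\]
Then $hH\,\Box=-2\pa_{\tilde s}\pa_{\tilde q}-\Delta_{\tilde y}$. By \eqref{Hsize}, in $C^\infty$ on bounded sets of the new variables,
\begin{equation}\label{coord}
\frac{\tau-\tau_0}{h}\to\tilde s,\qquad \frac{q-q_0}{h}\to\tilde q,\qquad \frac{\omega-\omega_0}{h}\to0,\qquad
\frac Dh\to X:=A\tilde q-B\tilde s .
\end{equation}
Because $AB>0$, the planes $X=\text{const}$ are spacelike. Set
\[
\mathsf t=-X,\qquad \mathsf x=\big(A\tilde q+B\tilde s,\ \sqrt{2AB}\,\tilde y\big).
\]
Then $hH\,\Box=2AB(\pa_{\mathsf t}^2-\Delta_{\mathsf x})$. From now on, $\mathcal R$ and $\mathcal D$ are the cylinders of Section 2 in the coordinates $(\mathsf t,\mathsf x)$. Choose $K$, independent of $\ep$ and $\gamma$, so that $|\tilde s|,|\tilde q|,|\tilde y|\le K$ on $\mathcal D$. On $\mathcal R$ we have $1\le X\le2$.

\emph{Step 3: control of the solution on $\mathcal R$.} Let $\tau_2=\tau_0+2Kh$ and
\[
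\chi=\chi_0+(1-\chi_0)\,\zeta(D/h)\,\chi_2(q,\omega).
\]
Here $\zeta\in[0,1]$ is as in the proof of Proposition \ref{prop:lower}. The function $\chi_2\in[0,1]$ is a cutoff at scale $h$. It equals $1$ on $\{q\ge q_0-2Kh,\ |\omega-\omega_0|\le h\}$ and is supported in $\{q\ge q_0-3Kh,\ |\omega-\omega_0|\le2h\}$.

We check \eqref{hyp}. Its left side is at least $\frac15$ wherever $\varphi_\ep\le0$ or $\chi_2=0$. Elsewhere it is at least $\max\{D,h/4\}$, because $\chi=0$ once $D\le h/4$. On the support of $\chi_2$ we have $\varphi_\ep\le1/\tau_0+Ch$ by \eqref{record}, and so $D\ge(\tau_0-\tau)/\tau_0-Ch$. Since $\tau\le\tau_0+2Kh$, this proves \eqref{hyp} with $c_0$ independent of $\gamma$. We fix $\gamma$ by Lemma \ref{lem:trunc}, applied with $k+3$ derivatives. Here $k$ is the integer of Proposition \ref{prop:stab} for a bound $M$ depending only on $F,A,B,V_*$, which appears in Step 5.

Let $(\tau,q,\omega)$ be a point of $\mathcal R$. Suppose that $\tau'\le\tau$, $q\le q'\le R$ and $|\omega'-\omega|\le Ct_1^{-1/2}$. Since $t_1^{-1/2}=o(h)$, \eqref{record} and \eqref{coord} give
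\begin{equation}\label{Dlow}
D(\tau',q',\omega')\ge\tfrac34h+c\,(q'-q).
\end{equation}
Therefore $\chi=1$ and $V^\chi=V_\ep D^{-\kappa}$ at all such points. By \eqref{causal}, the truncated solution solves the original equation in the backward cone of every point of $\mathcal R$.

\emph{Step 4: convergence to a plane blowup solution.} By Lemma \ref{lem:trunc}, on $\mathcal R$ we have
\[
\psi=U+O(t_1^{-1/4}),\qquad U=-\int_q^RV_\ep D^{-\kappa}\,dq',
\]
and the error bound holds with $\Gamma$-derivatives up to order $k+3$. By \eqref{Hsize}, it also holds with derivatives in the variables $(\tau,q,\omega)/h$. The error still tends to zero after multiplication by $h^{\kappa-1}$.

By \eqref{Dlow}, $|U|\le C\log(1/h)$, and the derivatives of $h^{\kappa-1}U$ of each positive order in the variables $(\tau,q,\omega)/h$ are bounded. Moreover,
\begin{align*}
h\pa_q(h^{\kappa-1}U)&=V_\ep\,(D/h)^{-\kappa}\to V_*X^{-\kappa},\\
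h\pa_\tau(h^{\kappa-1}U)&=-\kappa h^\kappa\int_q^R\varphi_\ep V_\ep D^{-\kappa-1}dq'\\
&\to-\kappa BV_*\int_0^\infty(X+Aq'')^{-\kappa-1}dq''=-\frac BA\,V_*X^{-\kappa}.
\end{align*}
For the second limit we substitute $q'=q+hq''$ and use dominated convergence, which \eqref{Dlow} allows. Now put
\[
\tilde u=\ep^{-1}(1+t_0)^{\frac{N-1+\mu}2}h^{\kappa-1}u .
\]
Then $\tilde u=(1+O(H/t_0))\,h^{\kappa-1}\psi$, and the $O$-term obeys the same bound after differentiation in the new variables. By \eqref{Hsize}, $(H/t_0)\,h^{\kappa-1}\log(1/h)\to0$. Hence \eqref{coord} and the Arzel\`a--Ascoli theorem give
\begin{equation}\label{limit}
d\tilde u\to\frac{V_*}{A}X^{-\kappa}\,dX=-\frac{V_*}{A}\,(-\mathsf t)^{-\kappa}\,d\mathsf t\qquad\text{in }C^k(\mathcal R).
\end{equation}

\emph{Step 5: conclusion.} Let $t_3=t_0+(K+2)H$, so that $\tau_\ep(t_3)\to1/B$. For small $\ep$, every point of $\mathcal D$ satisfies
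\[
t_3-t\ge H,\qquad \frac{q_0-q_1}{2}\le x_1-t-q_1\le C,\qquad |y|^2\le K^2hH .
\]
It follows that $\mathcal D\subset\mathcal C(t_3,(t_3+q_1)\omega_0)$.

Suppose that $T_\ep(q_1,\omega_0)>t_3$ along a sequence $\ep\to0$. Then \eqref{ndw} has a smooth solution on this cone. By Step 3 and Proposition \ref{prop:local}, it coincides on $\mathcal R$ with the truncated solution, so it satisfies \eqref{limit}. Since $H\dot\tau(t_0)=h$, the equation for $\tilde u$ in $\mathcal D$ is
\begin{align*}
-2\tilde u_{\tilde s\tilde q}-\Delta_{\tilde y}\tilde u
&=F\Big(\ho_0\tilde u_{\tilde q}+\frac{h}{2H}(1,\omega_0)\tilde u_{\tilde s}+\sqrt{\frac hH}\,(0,0,\nabla_{\tilde y}\tilde u)\Big)\\
&\quad+\frac{\mu}{1+t}\Big(H\tilde u_{\tilde q}-\frac h2\tilde u_{\tilde s}\Big).
\end{align*}
Thus, in the coordinates $(\mathsf t,\mathsf x)$, the function $v=-A\tilde u/V_*$ is smooth on $\mathcal D$ and solves
\[
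\Box v=G_\ep(\pa v)+\ell_\ep\cdot\pa v .
\]
Here $\ell_\ep\to0$ in $C^k(\mathcal D)$, and the homogeneous polynomials $G_\ep$ converge to a polynomial $G$ determined by $F(\ho_0),A,B,V_*$. Let $M$ exceed the absolute values of its coefficients.

By \eqref{limit}, $\pa v\to P_{0,0}$ in $C^k(\mathcal R)$. Passing to the limit in the equation shows that $G(e_0)=\kappa$. After multiplying $v$ by a constant $1+o(1)$, we may assume that $G_\ep(e_0)=\kappa$. For small $\ep$ this contradicts Proposition \ref{prop:stab}. Hence $T_\ep(q_1,\omega_0)\le t_3$ for all small $\ep$, which proves the upper bound.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
We have $\lifespan(u_\ep)\le T_\ep(q,\omega)$ for every $(q,\omega)$. Taking the infimum over $(q,\omega)$ of the limits in Theorem \ref{shape} gives $\limsup\tau_\ep(\lifespan(u_\ep))\le\tau_*$. The lower bound is Proposition \ref{prop:lower}, and the criterion for $\tau_*<\infty$ follows from Lemma \ref{lem:rad} {\bf (iii)}.
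\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A} S. Alinhac, {\it Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann.\ of Math.\ {\bf 149} (1999), 97--127; Part II, Acta Math.\ {\bf 182} (1999), 1--23.

\bibitem{C86} D. Christodoulou, {\it Global solutions of nonlinear hyperbolic equations for small initial data}, Comm.\ Pure Appl.\ Math.\ {\bf 39} (1986), 267--282.

\bibitem{C07} D. Christodoulou, ``The formation of shocks in 3-dimensional fluids,'' European Mathematical Society, 2007.

\bibitem{DS} R. Donninger, B. Sch\"orkhuber, {\it On blowup in supercritical wave equations}, Comm.\ Math.\ Phys.\ {\bf 346} (2016), 907--943.

\bibitem{F} F.G. Friedlander, {\it Radiation fields and hyperbolic scattering theory}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ {\bf 88} (1980), 483--515.

\bibitem{GLM} T.-E. Ghoul, J. Liu, N. Masmoudi, {\it Blow-up of the one-dimensional wave equation with quadratic spatial derivative nonlinearity}, preprint, 2025.

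\bibitem{G} P. Godin, {\it Lifespan of solutions of semilinear wave equations in two space dimensions}, Comm.\ Partial Differential Equations {\bf 18} (1993), 895--916.

\bibitem{HH} M. Hamouda, M.A. Hamza, {\it Improvement on the blow-up of the wave equation with the scale-invariant damping and combined nonlinearities}, arXiv:2008.02109.

\bibitem{H87} L. H\"ormander, {\it The lifespan of classical solutions of non-linear hyperbolic equations}, Lecture Notes in Math.\ {\bf 1256}, Springer, 1987, 214--280.

\bibitem{Hbook} L. H\"ormander, ``Lectures on nonlinear hyperbolic differential equations,'' Springer, 1997.

\bibitem{Ho} A. Hoshiga, {\it The existence of the global solutions to semilinear wave equations with a class of cubic nonlinearities in 2-dimensional space}, Hokkaido Math.\ J.\ {\bf 37} (2008), 669--688.

\bibitem{IS} M. Ikeda, M. Sobajima, {\it Life-span of solutions to semilinear wave equation with time-dependent critical damping for specially localized initial data}, Math.\ Ann.\ {\bf 372} (2018), 1017--1040.

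\bibitem{J81} F. John, {\it Blow-up for quasi-linear wave equations in three space dimensions}, Comm.\ Pure Appl.\ Math.\ {\bf 34} (1981), 29--51.

\bibitem{J87} F. John, {\it Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data}, Comm.\ Pure Appl.\ Math.\ {\bf 40} (1987), 79--109.

\bibitem{KSS} M. Keel, H.F. Smith, C.D. Sogge, {\it Almost global existence for some semilinear wave equations}, J.\ Anal.\ Math.\ {\bf 87} (2002), 265--279.

\bibitem{KL} S. Kichenassamy, W. Littman, {\it Blow-up surfaces for nonlinear wave equations, I}, Comm.\ Partial Differential Equations {\bf 18} (1993), 431--452.

\bibitem{K} S. Klainerman, {\it The null condition and global existence to nonlinear wave equations}, Lectures in Appl.\ Math.\ {\bf 23}, Amer.\ Math.\ Soc., 1986, 293--326.

\bibitem{Ku} H. Kubo, {\it Asymptotic behavior of solutions to semilinear wave equations with dissipative structure}, Discrete Contin.\ Dyn.\ Syst.\ Suppl.\ (2007), 602--613.

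\bibitem{LT} N.-A. Lai, H. Takamura, {\it Nonexistence of global solutions of nonlinear wave equations with weak time-dependent damping related to Glassey conjecture}, arXiv:1711.07591.

\bibitem{PT} A. Palmieri, Z. Tu, {\it A blow-up result for a semilinear wave equation with scale-invariant damping and mass and nonlinearity of derivative type}, arXiv:1905.11025.

\bibitem{STW} K. Shao, H. Takamura, C. Wang, {\it Blow-up of solutions to semilinear wave equations with spatial derivatives}, arXiv:2406.02098.

\bibitem{SS} H.F. Smith, C.D. Sogge, {\it Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm.\ Partial Differential Equations {\bf 25} (2000), 2171--2183.

\bibitem{S} J. Speck, ``Shock formation in small-data solutions to 3D quasilinear wave equations,'' Amer.\ Math.\ Soc., 2016.

\bibitem{Z} Y. Zhou, {\it Blow up of solutions to the Cauchy problem for nonlinear wave equations}, Chinese Ann.\ Math.\ Ser.\ B {\bf 22} (2001), 275--280.

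\end{thebibliography}
\end{document}
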